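# The Spectral Efficiency of the Bandlimited Nonlinear Schrödinger Channel Is Unbounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stochastic nonlinear Schrödinger channel in which the signal is confined to a fixed band along the whole fiber, with cyclic blocks whose length tends to infinity at fixed power. It is shown that the capacity per unit bandwidth is at least $(\frac14-o(1))\log\mathrm{SNR}$, for anomalous, normal, zero and higher-order dispersion. Together with the known upper bound $\log(1+\mathrm{SNR})$, this determines the order of growth and shows that the model has no nonlinear Shannon limit. The transmitter spends about half of its energy on one pilot soliton. The pilot crosses the data a number of times proportional to the power, and each crossing acts as an all-pass filter. The dispersion created in this way suppresses the nonlinear interference.

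**Keywords:** Optical fiber, channel capacity, nonlinear Shannon limit, soliton, Szegő equation.

## I. Introduction

The rates known to be achievable on waveform models of optical fiber at fixed bandwidth stop growing beyond a certain launch power [1]–[3]. A basic open question is whether this "nonlinear Shannon limit" belongs to the channel or only to the transmission schemes [4].

Yousefi, Kramer and Kschischang [5] (see also [6]) studied the stochastic nonlinear Schrödinger (NLS) equation with signal and noise confined to a common band at every distance. They proved

$$\mathcal C(\mathrm{SNR})\le\log(1+\mathrm{SNR}) \tag{1}$$

and left the behavior at high power open. We know of no published lower bound for this channel that tends to infinity.

Unbounded lower bounds are known when the nonlinearity acts on each time sample separately. This covers the per-sample channel without dispersion [7] and split-step models with many segments [8], [9]. The closest result is that of Sefidgaran and Yousefi [9], who obtain the pre-log $1/2$ for a fixed number of samples and list the absence of a bandwidth constraint among the limitations of their model.

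These bounds rely on the near conservation of each sample's intensity. That property is lost when out-of-band mixing products are removed instead of being aliased. Kramer [10] showed that per-sample models can be misleading about bandlimited systems.

This paper makes three contributions.

*a)* The capacity of the bandlimited channel, in the limit of long blocks, has pre-log at least $1/4$ (Theorem 1). This holds for every dispersion, including the anomalous dispersion of standard fiber.

*b)* The band limitation is shown to support a soliton whose speed is proportional to its energy. It has no internal modes, and it gives the waves that cross it a phase shift that is not affine in frequency.

*c)* In the presence of this soliton, the channel is reduced to a reference channel with dispersion proportional to the launch power. The nonlinear interference in that channel is bounded uniformly in the block length.

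Several ideas come from elsewhere. The soliton is a perturbation of the traveling wave of the cubic Szegő equation [11], [12], and conjugation by a Blaschke product appears in [12]. Modulation equations, spectral projections and local smoothing are standard in soliton stability theory [13], [14]. Subtracting a linear response before applying Girsanov's theorem is related to the time-shifted Girsanov method [15]. Estimating a normal form under an invariant measure follows [16], and the last stability estimate is of Yudovich type.

Sections II and III give the notation and the model. The main theorem is stated in Section IV and derived in Section V from five lemmas, which are proved in Section VI. The Appendix lists the standard tools.

## II. Notation

Rates are in nats, $i=\sqrt{-1}$, and $D=-i\partial_t$. The band is $I=[0,\Omega]$. For block length $n$, put
$$\kappa=\Omega/n,\qquad k_m=(m-\tfrac12)\kappa,\qquad T=2\pi/\kappa .$$
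The signal space $\mathbb B$ consists of the functions $f(t)=\kappa\sum_{m=1}^n\hat f(k_m)e^{ik_mt}$, with inner product $\langle f,g\rangle=\frac1{2\pi}\int_{-T/2}^{T/2}f\bar g\,dt$. The orthogonal projection onto $\mathbb B$ is $\Pi$, and $\delta_t\in\mathbb B$ reproduces the value at $t$. We call this setting *the circle*. On *the line*, $\kappa\sum$ becomes $\int_I dk$ and $T=\infty$.

Let $\langle t\rangle=1+\operatorname{dist}(t,T\mathbb Z)$ and $\|f\|_-=\|\langle t\rangle^{-1}f\|$. Let $\|\cdot\|_+$ be the dual norm on $\mathbb B$. An operator is *local* if it is bounded from $\|\cdot\|_-$ to $\|\cdot\|_+$ uniformly in $n$.

The same notation is used componentwise on $\mathbb B\times\overline{\mathbb B}$, and $\mathbf w=(w,\bar w)$. The Hilbert–Schmidt norm is $\|\cdot\|_{HS}$.

Constants $C$ never depend on $n$, and they depend on the power only in Section VI-E. We write $X\prec Y$ for $X\le n^{o(1)}Y$. "With high probability" (w.h.p.) means with probability tending to one as $n\to\infty$.

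## III. Bandlimited Model

### A. Continuous-time model

The field obeys
$$\partial_zu=-i\tfrac{\beta_2}{2}\partial_t^2u+i\gamma\,\Pi(|u|^2u)+\text{noise},\qquad\gamma\ne0,$$
where the noise is white in distance and in the band. This is the Fourier-truncated model of [5].

Rescaling time and shifting the carrier maps the band to $I$, for any $\Omega$ we choose. Rescaling distance and amplitude, and conjugating if $\gamma<0$, gives

$$du=i\big[b(D)u+\Pi(|u|^2u)\big]dz+\sigma\,dW,\qquad 0\le z\le1. \tag{2}$$

Here $W$ is a standard complex Brownian motion on $\mathbb B$. We allow $b$ to be any real polynomial. Neither $b$ nor $\sigma>0$ depends on $n$.

### B. Capacity

With $\mathrm{SNR}=\mathcal P/\sigma^2$, define

$$\mathcal C(\mathrm{SNR})=\liminf_{n\to\infty}\ \frac1n\sup\Big\{I\big(u(0);u(1)\big):\ \mathbb E\|u(0)\|^2\le n\mathcal P\Big\}. \tag{3}$$

A block of $n$ modes has time–bandwidth product $n$, so (3) is a spectral efficiency. The proof of (1) uses only the conservation of energy and of phase volume, and applies to every $b$.

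### C. Limitations of the model

The band limitation in (2) is ideal and distributed. Nothing is claimed for a fiber without in-line filtering.

Blocks are cyclic, as in [5] and [9], and only the average power is constrained. Both features are used: the pilot circles the block many times, and its peak power grows with $n$.

## IV. A Capacity Lower Bound

**Theorem 1.** *For every real polynomial $b$ and every $\sigma>0$,*
$$\liminf_{\mathrm{SNR}\to\infty}\frac{\mathcal C(\mathrm{SNR})}{\log\mathrm{SNR}}\ \ge\ \frac14 .$$
*In particular, by (1), $\mathcal C(\mathrm{SNR})=\Theta(\log\mathrm{SNR})$.*

The scheme uses a pilot of energy about $N$ and Gaussian data of variance $G$ per mode, where
$$N=n\mathcal P/2,\qquad G=\mathcal P^{1/4}.$$
The pilot moves at speed $N$, so it crosses each symbol $N/T=\Omega\mathcal P/4\pi$ times. We bound the remaining interference by $G^4/\mathcal P$, up to logarithms. This explains the choice of $G$.

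## V. Proof of Theorem 1 and Related Results

### A. The pilot soliton

**Lemma 1.** *Let $\Omega$ be large. For $p=(\omega,c)$ near $p_0=(1,1)$, the equation*
$$\Pi(|Q_p|^2Q_p)=(\omega+cD)Q_p \tag{4}$$
*has a solution on the line whose spectrum $q_p$ is real on $I$ and analytic near $I\times\{p_0\}$. Write $Q=Q_{p_0}$. Then $\|Q\|^2<3/2$. At $p_0$, the four functions*
$$X_p=(iQ_p,\ iDQ_p,\ \partial_\omega Q_p,\ \partial_cQ_p)$$
*are independent over $\mathbb R$, and $p\mapsto(\|Q_p\|^2,\langle DQ_p,Q_p\rangle)$ has an invertible derivative.*

On the circle, the same symbols denote the functions with the sampled spectra $q_p(k_m)$. These functions are $O(1/\langle t\rangle)$. By the midpoint rule, (4) and its $p$-derivatives hold up to a residual of norm $O(\kappa^2)$.

Ignoring dispersion and noise, the pilot is $\sqrt N e^{iNz(1+D)}Q$. In its frame, a small perturbation obeys $\partial_z\mathbf w=-iN\mathcal A\mathbf w$, where
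$$\mathcal A=\mathrm J+D+\Pi\mathcal V,\qquad \mathrm J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \mathcal V=\begin{pmatrix}-2|Q|^2&-Q^2\\ \bar Q^2&2|Q|^2\end{pmatrix}.$$

**Lemma 2.** *Let $\Omega$ be large.*

*(a) On the line, and on the circle for large $n$, the spectrum of $\mathcal A$ lies within $1/4$ of $\{0\}\cup\pm[1,1+\Omega]$, and the resolvent is uniformly bounded elsewhere. Let $P_0,P_\pm$ be the three Riesz projections. Then $P_0$ has rank four, and $\|g\|\le\|f\|/2$ for every $(f,g)\in\operatorname{Ran}P_+$.*

*(b) On the line, $\mathcal A$ has no eigenvalue $\nu$ with $\Re\nu\ge1/2$. It also has no threshold resonance, that is, no nonzero solution of $\mathcal A\psi=\nu\psi$ with $\nu\in\{1,1+\Omega\}$ and $\psi\in\mathbb C\,(e^{i(\nu-1)t},0)+L^2$.*

From now on $\Omega$ is a fixed large constant.

### B. Linear waves

Give $\mathcal H=\operatorname{Ran}P_+$ the inner product $[f,g]=\langle\mathrm Jf,g\rangle$. By Lemma 2(a), its norm is equivalent to the usual one, and we use it on $\mathcal H$. The operator $\mathcal A$ is self-adjoint on $\mathcal H$. Let $\psi_m$ be an orthonormal eigenbasis, with eigenvalues $1+\lambda_m$.

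Let $E:\mathcal H\to\mathbb B$ take the first component, so that $E^*f=P_+(f,0)$. Put $U(s)=e^{-is\mathcal A}P_+$ and $\ell=T/\log n$.

**Lemma 3.** *The following hold on the circle.*

*(a) $P_0$ and $P_+-\operatorname{diag}(1,0)$ are local.*

*(b) Uniformly in $t,t'$ and $f\in\mathcal H$, and for fixed $\mathcal P$,*
$$\int_0^\infty e^{-s/\ell}|U(s;t,t')|\,ds\prec1,\qquad \int_{-2N}^{2N}|(U(s)f)(t)|^2ds\prec\|f\|^2. \tag{5}$$

*(c) The $\lambda_m$ become equidistributed in $I$. There is a bounded real-analytic function $\theta$ on $(0,\Omega)$ such that $|\theta'|\to\infty$ at both ends and $\theta''$ has finitely many zeros. For each $\eta\in(0,\frac12)$, uniformly over $\lambda_m,\lambda\in[\eta,\Omega-\eta]$ and $t$, as $n\to\infty$,*
$$\operatorname{dist}\Big(\frac{\lambda_m}{\kappa}-\theta(\lambda_m),\mathbb Z\Big)\to0,\qquad \sum_{|\lambda_m-\lambda|\le\kappa}|\psi_m(t)|^2\le C\kappa\log^2\eta. \tag{6}$$
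*The constant $C$ does not depend on $\eta$.*

Thus $2\pi\theta$ is the phase shift of one crossing.

### C. The reference channel

On $\mathcal H$, put
$$\mathcal L=N\mathcal A-b(\mathcal A-1),\qquad \mathcal N(x)=E^*\Pi(|Ex|^2Ex).$$
With $Z$ a standard complex Brownian motion on $\mathcal H$, consider
$$dx=i\big[-\mathcal Lx+\mathcal N(x)\big]d\tau+\sigma\,dZ,\qquad x(0)\sim\mathcal N_{\mathbb C}(0,G\,\mathrm{Id}). \tag{7}$$
The drift is divergence free and tangent to spheres. Hence $x(\tau)$ is exactly $\mathcal N_{\mathbb C}(0,G_\tau\mathrm{Id})$, where $G_\tau=G+\sigma^2\tau$.

**Lemma 4.** *For each $\epsilon>0$ there is a set $\mathcal K\subset I$ whose spectral projection $P_{\mathcal K}$, onto the modes with $\lambda_m\in\mathcal K$, has rank at least $(1-\epsilon)n$ for large $n$. For large $\mathcal P$, with $\varphi_0=2\Omega\int_0^1G_\tau d\tau$,*
$$\limsup_{n\to\infty}\frac1n\,\mathbb E\big\|P_{\mathcal K}\big(e^{i(\mathcal L-\varphi_0)}x(1)-x(0)\big)\big\|^2\le C_\epsilon\log^9\mathcal P .$$

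### D. Reduction to the reference channel

The transmitter sends $u(0)=\sqrt NQ+w(0)$, where $w(0)$ is defined by $P_+\mathbf w(0)=x(0)$ and $P_0\mathbf w(0)=0$. This determines $w(0)$, because the conjugation $(f,g)\mapsto(\bar g,\bar f)$ exchanges the ranges of $P_+$ and $P_-$. The mean energy is at most $\frac34n\mathcal P+CGn$, which is admissible for large $\mathcal P$.

**Lemma 5.** *Fix $\mathcal P$. One can couple (2) and (7), and find random reals $\phi,y$, such that the following holds. With $w=e^{-i(\phi+yD)}u(1)-\sqrt NQ$, as $n\to\infty$,*
$$y/N\to1,\qquad n^{-1/2}\big\|e^{i(\phi-y)}e^{i(y/N)\mathcal L}P_+\mathbf w-e^{i\mathcal L}x(1)\big\|\to0$$
*in probability.*

### E. Proof of Theorem 1

Clip $y$ to $[0,2N]$, and reveal $(\phi\bmod2\pi,\,y)$ to the receiver with precision $n^{-2}$. This increases the mutual information by at most $O(\log n)$.

By Lemma 5, the receiver can now compute $P_{\mathcal K}e^{i(\mathcal L-\varphi_0)}x(1)$ up to an error that is $o(\sqrt n)$ in probability. Let $\hat x$ be the projection of this estimate onto the ball of radius $\sqrt{2Gn}$. The ball contains $P_{\mathcal K}x(0)$ w.h.p., and the projection makes $\|\hat x-P_{\mathcal K}x(0)\|^2/n$ uniformly integrable. Lemma 4 therefore gives
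$$\mathbb E\|\hat x-P_{\mathcal K}x(0)\|^2\le n\big(C_\epsilon\log^9\mathcal P+o(1)\big).$$
The maximum-entropy bound on the estimation error yields
$$\mathcal C(\mathrm{SNR})\ge(1-\epsilon)\log\frac{\mathcal P^{1/4}}{C'_\epsilon\log^9\mathcal P}.$$
Let $\mathcal P\to\infty$ and then $\epsilon\to0$. ∎

## VI. Proofs

In Sections VI-A and VI-B we work on the line. Constants there are absolute, and $\varepsilon$ denotes any quantity that is $O(\Omega^Ce^{-\Omega/2})$.

### A. Proof of Lemma 1

For a profile with real spectrum, let $V$ and $H$ be the real symmetric operators with kernels $\widehat{|Q|^2}(k-k')$ and $\widehat{Q^2}(k+k')$. Put $A=1+k-2V$. At $p_0$, equation (4) reads $(1+k)q=Vq$, and its linearization is $A-H$.

*The half-line.* On $k>0$ there is the explicit solution $q_0=e^{-k/2}$, $Q_0=i/(t+i/2)$. Its operators $V_0,H_0$ have kernels $e^{-|k-k'|/2}$ and $(k+k')e^{-(k+k')/2}$. Let
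$$\mathcal S=\operatorname{span}\{q_0,kq_0\},\qquad B(t)=\Big(\frac{t-i/2}{t+i/2}\Big)^2 .$$
Multiplication by $B$ maps the functions with spectrum in $k>0$ isometrically onto $\mathcal S^\perp$, and $DB=2|Q_0|^2B$. Direct calculation gives
$$\begin{gathered}A_0q_0=-(1+k)q_0,\qquad A_0(kq_0)=-(2+k)q_0,\qquad H_0=-A_0\ \text{ on }\mathcal S,\\ A_0(Bf)=B(1+D)f,\qquad H_0(Bf)=0 .\end{gathered}\tag{8}$$
Hence $L_0=A_0-H_0$ is invertible and preserves $\mathcal S$. The operator $(1+k)^{-1/2}L_0(1+k)^{-1/2}$ is the identity minus a compact operator. So the compressions of $L_0$ to $L^2(I)$ have uniformly bounded inverses for large $\Omega$.

*Existence.* Let $\mathbb D$ be the complex $\frac12$-neighborhood of $I$. Write
$$Vq(k)=\int_0^k\mathsf v(k-k')q(k')dk'+\int_k^\Omega\mathsf v(k'-k)q(k')dk',\qquad \mathsf v(m)=\int_0^{\Omega-m}q(l)q(l+m)dl,$$
with integrals along straight segments. The set $\mathbb D$ is convex and symmetric about $\Omega/2$, so this is a cubic map of norm $O(\Omega^2)$ on $H^\infty(\mathbb D)$. At $q_0$, its value is $(1+k)q_0$ and its derivative is $2V_0+H_0$, both up to $\varepsilon$.

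The inverse of the compressed $L_0$ has norm $O(\Omega^C)$ on $H^\infty(\mathbb D)$. Indeed, first solve $L_0h=F$ in $L^2(I)$. Then $Y=V_0h$ satisfies
$$-Y''+Y/4=h=(2Y+H_0h+F)/(1+k),$$
and this linear differential equation continues $h$ to $\mathbb D$.

The contraction principle now gives a real solution with $\|q-q_0\|_{H^\infty(\mathbb D)}\le\varepsilon$. The implicit function theorem gives $q_p$, with
$$\partial_\omega q=-(A-H)^{-1}q,\qquad \partial_cq=-(A-H)^{-1}(kq).$$
The remaining claims follow because $L_0$ is invertible on $\mathcal S$. ∎

*Two sharper estimates.* Extend $q$ by zero and let $d=q-q_0$ on $k>0$. On $I$, the function $L_0d$ consists of terms quadratic and cubic in $d$. Beyond $\Omega$, $d$ has norm $e^{-\Omega/2}$. Hence $\|d\|\le Ce^{-\Omega/2}$.

Write $q_0=L_0\xi$ with $\xi\in\mathcal S$, so that $\langle q_0,d\rangle=\langle\xi,L_0d\rangle$. The part of this pairing on $I$ is $O(e^{-\Omega})$ by Young's inequality. Beyond $\Omega$, both factors have norm $O(\Omega e^{-\Omega/2})$. Therefore
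$$\big|\|Q\|^2-\|Q_0\|^2\big|\le C\Omega^2e^{-\Omega}. \tag{9}$$

Integration by parts gives $|Q-Q_0|\le\varepsilon/\langle t\rangle$. Put $\Delta=|Q-Q_0|(|Q|+|Q_0|)$ and $\varpi^2=\log(\Omega\langle t\rangle)$. By Cauchy–Schwarz,
$$\int\Delta\varpi^2dt+\|\Delta\varpi\|\le Ce^{-\Omega/2}\log\Omega. \tag{10}$$

### B. Proof of Lemma 2

Reflect the frequencies of the second component. The eigenvalue equation becomes
$$(A-\nu)f=Hg,\qquad (A+\nu)g=Hf. \tag{11}$$

*Part (a).* By (8), $\mathcal A$ is within $\varepsilon$ in norm of a direct sum of three operators:

- a bounded nilpotent $4\times4$ matrix on the restriction of $\mathcal S^2$ to $I$;
- a self-adjoint operator with spectrum in $[1,1+\Omega]$, acting in the first component;
- the negative of that operator, acting in the second component.

The kernels are Lipschitz, so passing to the circle adds an error that vanishes as $n\to\infty$. Perturbing the resolvent proves (a).

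*Part (b).* By (a), eigenvalues with $\Re\nu\ge\frac12$ are real. Put $\lambda=\nu-1$ and take $f,g$ with real spectra. In Cases 1 and 2, $f$ and $g$ also denote these spectra.

**Case 1: an eigenvalue with $\lambda\in I$.** The functions $(k-\lambda)f=2Vf+Hg$ and $(k+2+\lambda)g=2Vg+Hf$ are Lipschitz. Differentiate them in $k$, pair them with $f$ and $g$ respectively, and subtract.

The $V$ terms vanish because the differentiated kernel is odd. The $H$ terms cancel because the differentiated kernel is symmetric. This leaves
$$\|f\|^2+\big[(k-\lambda)f^2\big]_0^\Omega=\|g\|^2+\big[(k+2+\lambda)g^2\big]_0^\Omega .$$
The bracket on the left is nonnegative. The one on the right is at most $C\|f\|^2/\Omega$, since $|(2Vg+Hf)(\Omega)|\le C\|f\|$. As $\|g\|\le\|f\|/2$, we get $f=g=0$.

**Case 2: $\lambda\ge\Omega$, including a resonance.** Pair (11) with $(f,g)$:
$$\int(k-\lambda)f^2dk=2\langle Vf,f\rangle+\langle(A+\nu)g,g\rangle .$$
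A point mass of $f$ at $\lambda$ contributes nothing on the left. The left side is nonpositive, while $V$ and $A+\nu$ are positive. So $f=g=0$.

**Case 3: $\frac12\le\nu\le1$, including a resonance.** In the time domain write
$$f=Bf_1+s_1,\qquad g=Bf_2+s_2,\qquad s_1,s_2\in\mathcal S .$$
The spectra of $f_1,f_2$ lie in $I$. At a resonance $\hat f_1$ has a point mass at $0$, since $1-B\in\mathcal S$. Put
$$\mathsf e^2=\int k|\hat f_1|^2dk+\|f_2\|^2,\qquad \mathsf s=\|s_1\|+\|s_2\|,\qquad \mathsf a=|f_1(t=0)| .$$
Cauchy–Schwarz gives $|f_1(t)-f_1(0)|\le C\varpi(t)\mathsf e$.

Since $f$ is entire, $f_1+s_1/B=f/B$ has a double zero at $t=-i/2$. Hence
$$\Big|\int\hat f_1(k)(1-k/\Omega)e^{k/2}dk\Big|\le C\mathsf s .$$
Moreover,
$$\int_0^\Omega\frac{\big(1-(1-k/\Omega)e^{k/2}\big)^2}{k}\,dk\le C\Omega^{-3}e^\Omega .$$
Since $f_1(0)=\int\hat f_1$, it follows that
$$\mathsf a\le C\Omega^{-3/2}e^{\Omega/2}\,\mathsf e+C\mathsf s. \tag{12}$$

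Next, view $(f,g)$ as an approximate solution of the half-line system for $Q_0$. On $I$, its error is bounded using (10). Beyond $\Omega$, its error has norm at most $C(\mathsf a+\mathsf e\log\Omega+\mathsf s)$.

Pair this error with $\mathcal S^2$. The half-line system is invertible there, and unit vectors in $\mathcal S^2$ have tails of norm $O(\Omega e^{-\Omega/2})$. We obtain
$$\mathsf s\le C\Omega e^{-\Omega/2}(\mathsf a+\mathsf e\log\Omega+\mathsf s).$$
With (12), this gives $\mathsf s\le C\Omega^{-1/2}\mathsf e$.

Finally, (11) implies
$$\langle(A-\nu)f,f\rangle+\langle(A+\nu)g,g\rangle-2\langle Hf,g\rangle=0 .$$
With $A_0,H_0$ in place of $A,H$, the left side is at least $\mathsf e^2-C\mathsf s^2$, by (8). To bound the difference between the two forms, use $|B|=1$ on the real line. The term in $\mathsf a^2$ is controlled by (9), and the other terms by (10). Thus
$$\mathsf e^2\le C\mathsf s^2+C\Omega^2e^{-\Omega}\mathsf a^2+Ce^{-\Omega/2}\log\Omega\ \mathsf a(\mathsf e+\mathsf s)+\varepsilon(\mathsf e+\mathsf s)^2\le C\mathsf e^2/\Omega .$$
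So $\mathsf e=\mathsf s=\mathsf a=0$, and $f=g=0$. ∎

### C. Proof of Lemma 3

Let $\mathcal R(\nu)$ and $\mathcal R_0(\nu)$ be the resolvents of $\mathcal A$ and $\mathrm J+D$, both including $\Pi$.

*Part (a).* On the contours of Lemma 2(a), $\mathcal R_0$ is a smooth multiplier. Hence $\mathcal R-\mathcal R_0=-\mathcal R_0(\mathcal V-\mathcal V\mathcal R\mathcal V)\mathcal R_0$ is local. Integrate over the contours.

*A compactness argument.* Let $\nu=1+\lambda$ with $\Re\nu\ge\frac12$, and let $\lambda_0$ be the point of $I$ nearest to $\lambda$. On $[-T/2,T/2]$, split
$$\mathcal R_0=\mathcal R_0^{\rm reg}+\Gamma_n(\lambda)\langle\cdot,e\rangle e,\qquad \Gamma_n(\lambda)=\sum_m\frac{\kappa}{k_m-\lambda},\qquad e=(e^{i\lambda_0t},0).$$
The kernel of $\mathcal R_0^{\rm reg}$ is $O(\log(2+|t-t'|))$. It converges pointwise if $n\to\infty$ and $\nu$ converges. Since $|\mathcal V|\le C\langle t\rangle^{-2}$, the operators $\mathcal R_0^{\rm reg}\mathcal V$ then converge in the Hilbert–Schmidt norm associated with $\|\cdot\|_-$.

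Suppose also that $\Gamma_n\to\Gamma\in\mathbb C\cup\{\infty\}$. Take vectors with $\|\psi\|_-=1$ that are eigenvectors of $\mathcal A$, or satisfy $\|(1+\mathcal R_0\mathcal V)\psi\|_-\to0$. A subsequence converges to a nonzero solution on the line of
$$\psi+\mathcal R_0^{\rm reg}\mathcal V\psi+\alpha e=0,\qquad \alpha=\Gamma\varphi_1(\lambda_0),\qquad \varphi=\widehat{\mathcal V\psi}. \tag{13}$$
For $\Gamma=\infty$, the middle condition means $\varphi_1(\lambda_0)=0$. This includes eigenvalues with $\lambda=k_m$, for which that term is omitted from $\mathcal R_0^{\rm reg}$.

If the limit $\lambda$ is outside $I$, then $\psi$ is an eigenfunction, which Lemma 2(b) excludes.

If $\lambda\in I$, pairing (13) with $\mathrm J\mathcal V\psi$ shows that $\alpha\overline{\varphi_1(\lambda)}$ is real. Also $\varphi\in H^1$, so $\varphi_1(\lambda)=0$ implies $\psi+\alpha e\in L^2$ by Hardy's inequality. Lemma 2(b) therefore excludes every nonreal $\Gamma$. At an endpoint of $I$ it also excludes $\Gamma=\infty$.

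When $\Im\lambda\ge\kappa$, the limit $\Gamma$ is nonreal at interior points and infinite at the endpoints. For large $|\nu|$, the operator $\mathcal R_0\mathcal V$ is small. Consequently, for large $n$,
$$\|(1+\mathcal R_0\mathcal V)^{-1}\|_{-\to-}\le C\qquad(\Re\nu\ge\tfrac12,\ \Im\nu\ge\kappa). \tag{14}$$

*Part (b).* For real $\xi$, let $\mathsf R(\xi)=\langle t\rangle^{-1}\mathcal R(\xi+i/\ell)P_+\langle t\rangle^{-1}$. We claim that
$$\int\|\mathsf R(\xi+h)-\mathsf R(\xi)\|_{HS}^2\,d\xi\prec h,\qquad 1/n\le h\le1/8. \tag{15}$$
Outside $[\frac12,\Omega+2]$ the derivative of $\mathsf R$ is $O((1+\xi^2)^{-1})$. Inside, $\mathcal R(1-P_+)$ has a bounded derivative, and
$$\mathcal R(\nu')-\mathcal R(\nu)=(1+\mathcal R_0(\nu')\mathcal V)^{-1}\big(\mathcal R_0(\nu')-\mathcal R_0(\nu)\big)(1+\mathcal V\mathcal R_0(\nu))^{-1}.$$
The outer factors have weighted norms $\prec1$, by (14) and $|\mathcal R_0(t,t')|\le C\log n$.

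The free group $U_0(s)=e^{-is(\mathrm J+D)}$ has kernel $O(1/\langle t-t'-s\rangle)$. So its weighted Hilbert–Schmidt norm is $O(1/\langle s\rangle)$. By Plancherel, the middle factor contributes at most
$$C\int_0^\infty|e^{ihs}-1|^2e^{-2s/\ell}\langle s\rangle^{-2}ds\le Ch .$$
Here the recurrences at multiples of $T$ contribute $O(1/n)$, by the choice of $\ell$. This proves (15).

Apply Plancherel to (15), and then Cauchy–Schwarz on each dyadic range $s\asymp1/h$. The ranges $s\le C$ and $s\ge n$ are bounded trivially. We obtain
$$\int_0^\infty e^{-s/\ell}\|U(s)\|_{+\to-}\,ds\prec1 .$$
For the free group, both $|U_0(s;t,t')|$ and $\|U_0(\pm s)\delta_t\|_-$ have $e^{-s/\ell}$-weighted integrals $O(\log n)$. Now use part (a) and the two Duhamel formulas
$$U=P_+U_0-i\,U*\mathcal VU_0,\qquad U=U_0P_+-i\,U_0*\mathcal VU,$$
where $*$ is convolution in $s$. The first gives $\int e^{-s/\ell}\|U(s)\delta_{t'}\|_-ds\prec1$. The second then gives the first bound in (5).

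The second bound in (5) follows on each interval of length $\ell$ by the $TT^*$ argument and Young's inequality. There are $O(\log n)$ such intervals.

*Part (c).* By (a), $\operatorname{Tr}_{\mathcal H}(\mathcal A-1)^r=\operatorname{Tr}D^r+O(1)$ for each $r$. This gives equidistribution.

If $\Im\lambda=\kappa$ and $\Re\lambda$ is at distance at least $\eta/2$ from the endpoints of $I$, then $|\mathcal R_0(t,t')|\le C|\log\eta|$. This follows from the uniform boundedness of the partial sums of $\sum\sin(mx)/m$. By (14) and the resolvent identity, $|\mathcal R(t,t)|\le C\log^2\eta$. Taking the imaginary part of the spectral expansion of $\mathcal RP_+$ gives the second estimate in (6).

To construct $\theta$, shift the frequencies of second components by $\Omega$, so that both components live on $I$. Then $\Pi\mathcal V$ is convolution with a continuous matrix kernel. By Lemma 1, its restrictions to $[0,\Omega]$ and $[-\Omega,0]$ extend analytically to neighborhoods of these intervals. Call its columns $\mathsf k_1,\mathsf k_2$. For $\lambda\in I$, the first equation of (13) is equivalent to
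$$\varphi(k)+\alpha\mathsf k_1(k-\lambda)+\int_I\frac{\mathsf k_1(k-k')\varphi_1(k')-\mathsf k_1(k-\lambda)\varphi_1(\lambda)}{k'-\lambda}dk'+\int_I\frac{\mathsf k_2(k-k')\varphi_2(k')}{k'-\Omega-2-\lambda}dk'=0 .$$

Substitute $k=\lambda+\xi\lambda$ for $-1\le\xi\le0$ and $k=\lambda+\xi(\Omega-\lambda)$ for $0\le\xi\le1$, and likewise for $k'$. Then $dk'/(k'-\lambda)=d\xi'/\xi'$, and the kernels are Lipschitz in $(\xi,\xi')$. The integral operators therefore map $C^{1/2}[-1,1]$ to $C^{3/4}[-1,1]$. They depend analytically on $\lambda$ in a neighborhood of the closed interval $I$.

Add the equation $\alpha-i\varphi_1(\lambda)=1$. The resulting system is Fredholm of index zero. It is injective because $\Gamma=i$ is excluded. Its unique solution is thus analytic in $\lambda$.

Consequently, (13) has a nonzero solution only for $\Gamma=\Gamma_*(\lambda):=\alpha/\varphi_1(\lambda)$. This function is meromorphic near $I$, real on $I$ away from its poles, and finite at both endpoints. Let $\theta$ be a continuous solution of
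$$\pi\tan(\pi\theta(\lambda))=\Gamma_*(\lambda)-\log\frac{\Omega-\lambda}{\lambda}.$$
Then $\theta$ is bounded and analytic on $(0,\Omega)$. As $\lambda\to0$,
$$\theta'\sim(\lambda\log^2\lambda)^{-1},\qquad \theta''\sim-(\lambda\log\lambda)^{-2},$$
and the behavior at $\Omega$ is similar. So $\theta''$ has finitely many zeros.

For real $\lambda\in[\eta,\Omega-\eta]$, the partial fraction expansion of the tangent gives
$$\Gamma_n(\lambda)=\log\frac{\Omega-\lambda}\lambda+\pi\tan\frac{\pi\lambda}\kappa+o(1).$$
The compactness argument, applied to eigenvectors, now gives the first statement in (6). ∎

### D. Proof of Lemma 4

Let $\mathcal K$ be a finite union of closed intervals in $(0,\Omega)$, of total length greater than $(1-\epsilon)\Omega$, on which $\theta'$ avoids its finitely many critical values. Write $x=\sum x_m\psi_m$ and $\mathcal L\psi_m=L_m\psi_m$. For a quadruple of modes $(m_1,\dots,m_4)$, abbreviated $1,2,3,4$, put
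$$S=\frac1{2\pi}\int E\psi_1\,E\psi_2\,\overline{E\psi_3}\,\overline{E\psi_4}\,dt,\qquad \Delta=L_1+L_2-L_3-L_4 .$$

Restriction to the diagonal, $F\mapsto F(t,\dots,t)$, is bounded from $\mathbb B^{\otimes r}$ to $L^2(dt)$ for each $r\ge1$. Hence the tensor $S$ has bounded operator norm from any $r$ of its indices to the other $4-r$, for $1\le r\le3$. In particular, $\sum|S|^2\le C$ when one index is fixed.

*Counting resonances.* We claim that for $\Lambda\ge1$ and large $n$,
$$\sum_{\lambda_4\in\mathcal K,\ |\Delta|\le\Lambda}|S|^2\le Cn\frac{\Lambda}{\mathcal P}\log^9\mathcal P. \tag{16}$$
We may assume $\Lambda\le\mathcal P$. Take $\eta=1/\mathcal P$. Quadruples containing a mode outside $[\eta,\Omega-\eta]$ contribute $O(\eta n)$.

Group the other modes by the integer nearest to $\lambda_m/\kappa-\theta(\lambda_m)$. By (6) and Cauchy–Schwarz, four given groups contribute at most $CT^2(\kappa\log^2\eta)^4\le C\kappa^2\log^8\mathcal P$.

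Put $\Theta=\theta(k_1)+\theta(k_2)-\theta(k_3)-\theta(k_4)$, where $k_3=k_1+k_2-k_4$. Since $N\kappa=\Omega\mathcal P/2$, the condition $|\Delta|\le\Lambda$ forces
$$\operatorname{dist}(\Theta,\mathbb Z)\le\delta:=C\Lambda/\mathcal P$$
at the frequencies of the groups. Since $\theta$ is bounded, three groups determine the fourth up to boundedly many choices.

By Riemann sums, the number of admissible quadruples of groups is therefore at most
$$C\kappa^{-3}\int\beta(k_4)\,\mathbf 1\{\operatorname{dist}(\Theta,\mathbb Z)\le2\delta\}\,dk_1dk_2dk_4 .$$
Here $\beta$ is a smooth cutoff equal to one near $\mathcal K$, on whose support $\theta'$ still avoids its critical values. Majorizing by a Fejér kernel bounds the integral by
$$C\delta\sum_{|l|\le1/\delta}\int|K_l(t)|^3|\tilde K_l(t)|\,dt,\qquad K_l(t)=\int_Ie^{i(2\pi l\theta(k)+kt)}dk,$$
where $\tilde K_l$ is the same integral with the factor $\beta$.

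Choose a compact neighborhood $Y$ of $\theta'(\operatorname{supp}\beta)$ that contains no critical value. If $-t/2\pi l\in Y$, van der Corput's lemma gives $|K_l|+|\tilde K_l|\le C|l|^{-1/2}$. This uses that $\theta'$ is piecewise monotone and tends to infinity in modulus at both ends. For other $t$, integration by parts gives $|\tilde K_l|\le C(|l|+|t|)^{-2}$.

The $l$-th term is thus $O(1/(1+|l|))$, and the integral is $O(\delta\log\mathcal P)$. This proves (16).

*Normal form.* Use Wick ordering for the variance $G_\tau$. By Lemma 3(a),
$$\varrho(t):=\sum_m|E\psi_m(t)|^2=\Omega+O(\langle t\rangle^{-2}).$$
Therefore
$$\mathcal N(x)={:}\mathcal N{:}(x)+2G_\tau\Omega x+\mathsf Hx,\qquad \|\mathsf H\|_{HS}\le CG .$$
A deterministic phase rotation removes the middle term and accounts for $\varphi_0$. For $m=m_4$ with $\lambda_m\in\mathcal K$, define
$$\chi_m=\sum_{|\Delta|>G}\frac S\Delta\,{:}x_1x_2\bar x_3{:}\,,\qquad r_m=\sum_{|\Delta|\le G}S\,{:}x_1x_2\bar x_3{:}\,.$$
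The Itô correction of a Wick polynomial cancels its explicit $\tau$-derivative. Hence
$$e^{-iL_m\tau}d\big[e^{iL_m\tau}(x_m+\chi_m)\big]=\big[ir_m+i(\mathsf Hx)_m+\nabla\chi_m\cdot i({:}\mathcal N{:}+\mathsf Hx)\big]d\tau+\sigma(dZ_m+\nabla\chi_m\cdot dZ). \tag{17}$$

Every term can be estimated under the Gaussian law of $x(\tau)$. By (16) and a dyadic sum,
$$\sum_m\mathbb E|r_m|^2\le Cn\frac{G^4}{\mathcal P}\log^9\mathcal P,\qquad \sum_m\mathbb E|\chi_m|^2\le Cn\frac{G^2}{\mathcal P}\log^9\mathcal P .$$
In the product formula for $\nabla\chi_m\cdot i{:}\mathcal N{:}$, the coefficients of $\chi_m$ are contracted with one, two or three indices of $S$. The operator bounds on $S$ and $\mathsf H$ give
$$\mathbb E\big|\nabla\chi_m\cdot i({:}\mathcal N{:}+\mathsf Hx)\big|^2\le CG^2\,\mathbb E|\chi_m|^2 .$$
Finally, $\mathbb E\|\mathsf Hx\|^2=O(G^3)$ is independent of $n$, and the martingale terms have total variance $O(n)$. Integrate (17) over $[0,1]$ and use $G^4=\mathcal P$. ∎

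### E. Proof of Lemma 5

Constants may now depend on $\mathcal P$. Put $M=n^{1/100}$. We extend (2) beyond $z=1$ for convenience.

**Step 1: tails of the reference process.** Choose $c_0>0$ such that $\mathbb Ee^{c_0|x(\tau,t)|^2}\le2$ for $\tau\le2$. Let
$$\mathcal G=\Big\{f\in\mathcal H:\int e^{c_0|f|^2}dt\le4T\Big\}.$$
Then $x(\tau)\in\mathcal G$ with probability at least $1/2$. By Bernstein's inequality, elements of $\mathcal G$ satisfy $\|f\|_\infty^2\le C\log n$. Within distance $M$ of $\mathcal G$, we have $\|f\|_\infty\le CM$ and $\|f\|+\|\mathcal N(f)\|\le C\sqrt n$.

We claim that, for a constant $K$ and with probability at least $1-e^{-M^2/C}$,
$$\sup_{\tau\le2}\operatorname{dist}(x(\tau),\mathcal G)<M,\qquad \sup_t\int_0^2|x(\tau,t)|^4d\tau<K. \tag{18}$$

For the first bound, apply Gaussian concentration on a grid of mesh $n^{-3}$. Between grid points, $x$ moves by at most one, except with probability $e^{-n/C}$.

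For the second, cut $[0,2]$ into intervals of length $L/N$, where $L=n^{1/4}$. On the interval starting at $\tau_0$, the vector $x(\tau_0+s/N)$ is the sum of three terms:

- $U(s)x(\tau_0)$;
- a drift term of norm $O(L/\sqrt n)$;
- a Gaussian term of pointwise variance $O(L/n)$.

The seminorm $(L^{-1}\int_0^L|(U(s)f)(t)|^4ds)^{1/4}$ has bounded Gaussian mean. By (5), its Lipschitz constant is $\prec L^{-1/4}$. Concentration bounds it by a constant, except with probability $\exp(-n^{1/8-o(1)})$. The Gaussian term is bounded in the same way. A union bound over the intervals and a grid of mesh $1/n$ in $t$ proves (18).

**Step 2: modulation.** Write
$$u=e^{i(\phi+yD)}(\sqrt NQ_p+w),$$
with $(\phi,y,p)$ absolutely continuous and initially $(0,0,p_0)$. Put
$$a=\sqrt N(p-p_0),\qquad \mu=(\dot\phi-N\omega,\ \dot y-Nc,\ \dot\omega,\ \dot c).$$
Then (2) becomes
$$d\mathbf w=\Big[-i(\dot\phi\,\mathrm J+\dot yD+N\Pi\mathcal V_p)\mathbf w+\sqrt N(\mathbf F_0-\mu\cdot\mathbf X_p)+\mathbf Y\Big]dz+\sigma\,d\tilde{\mathbf W}. \tag{19}$$
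Here $\mathcal V_p$ is the potential of $Q_p$, $\tilde W$ is a standard Brownian motion, and
$$Y=ib(D)w+i\Pi(|w|^2w),\qquad F_0=i\Pi(2Q_p|w|^2+\bar Q_pw^2)+F_0' .$$
The term $F_0'$ contains $ib(D)Q_p$ and $iN$ times the residual of (4), so $\|F_0'\|_+\le C$.

Differentiating (4) gives $\mathcal A^2\mathbf X_{p_0}=O(\kappa^2)$. Thus $P_0\mathbf X_p$ is a basis of $\operatorname{Ran}P_0$ with uniform bounds, and
$$\|P_+\mathbf X_p\|_+\le C(1+|a|)/\sqrt N .$$

Choose $\mu$ so that $P_0$ annihilates the drift in (19). Then $\zeta:=P_0\mathbf w=\sigma P_0\tilde{\mathbf W}$ is a finite-dimensional Brownian motion of bounded variance.

As long as $\|w\|_\infty\le CM$ and $|a|\le M^2$, this choice is a nonsingular $4\times4$ real linear system for $\mu$. Its largest term is $N\mathcal A\zeta$, and its solution satisfies
$$|\mu|\le C\sqrt N\|\zeta\|+CM^3 .$$
With $\mathsf h=1+|a|+\|\zeta\|$, it follows that $\dot\phi-N$, $\dot y-N$ and $N(p-p_0)$ are $O(\sqrt N\,\mathsf h)$.

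**Step 3: the radiation equation.** Put $v=e^{i(\phi-y)}P_+\mathbf w$. Then $|w(t)|\le2|v(t)|+C\|\zeta\|$. Use the identity
$$\dot\phi\,\mathrm J+\dot yD+N\Pi\mathcal V_p=\dot y\mathcal A+(\dot\phi-\dot y)\mathrm J+\Pi(N\mathcal V_p-\dot y\mathcal V).$$
By Lemma 3(a), the operator $P_+(\mathrm J-1)$ is local, and $w$ differs from $e^{-i(\phi-y)}Ev$ by a local operator applied to $\mathbf w$. Also $E^*b(D)E-b(\mathcal A-1)$ is local on $\mathcal H$. Applying $P_+$ to (19) gives
$$dv=\big[-i\dot y\mathcal Av+ib(\mathcal A-1)v+i\mathcal N(v)+\sqrt NP_+F\big]dz+\sigma e^{i(\phi-y)}P_+d\tilde{\mathbf W}, \tag{20}$$
where $F=\Pi F_1+F_2$ and
$$|F_1(t)|\le C\frac{1+|v(t)|^2+\|\zeta\|^2}{\langle t\rangle},\qquad \|F_2\|_+\le C(1+|a|)(1+\|\zeta\|)^2(1+\|v\|_-). \tag{21}$$
The term $F_1$ contains the quadratic part of $F_0$. It also contains the error from replacing $w$ by $e^{-i(\phi-y)}Ev$ in the cubic term, which is $O(M^3/\langle t\rangle)$ before division by $\sqrt N$. All other errors belong to $F_2$.

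Now use $\tau=y/N$ as the independent variable. Then $z'=dz/d\tau=1+O(\mathsf h/\sqrt N)$, and $d\tilde W=\sqrt{z'}\,dW'$ for a Brownian motion $W'$.

The map $\mathsf U=(E^*E)^{-1/2}E^*$ satisfies $\mathsf U\mathsf U^*=\mathrm{Id}$. So $dZ=e^{i(\phi-y)}\mathsf U\,dW'$ defines a standard Brownian motion on $\mathcal H$. Let $x$ solve (7) with this $Z$.

Since $E^*E-\mathrm{Id}$ is local, the noise in (20) equals $\sigma\,dZ+\sigma\,\Xi\,dW'$, where
$$\|\Xi\|_{HS}\le C\mathsf h,\qquad \|\Xi^*f\|\le C\|f\|_-+C\mathsf hN^{-1/2}\|f\|. \tag{22}$$

**Step 4: subtracting the linear response.** Define $\rho=\rho_1+\rho_2$ by
$$\rho_1(\tau)=\sqrt N\int_0^\tau e^{-N(\tau-\tau')/\ell}\,U(N(\tau-\tau'))F\,z'\,d\tau',\qquad \rho_2(\tau)=\sigma\int_0^\tau U(N(\tau-\tau'))\,\Xi\,dW' .$$
Then $\tilde v=v-\rho$ solves (7) with the additional drift
$$\mathsf d=i(z'-1)\big[b(\mathcal A-1)v+\mathcal N(v)\big]+ib(\mathcal A-1)\rho+i\big[\mathcal N(v)-\mathcal N(\tilde v)\big]+\frac N\ell\rho_1 .$$

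Let $\tau_*\le2$ be the first time at which $\tilde v$ violates one of the bounds (18), restricted to $[0,\tau]$, or at which one of the following fails:
$$|a|<M^2,\qquad \|\zeta\|<\log\log n,\qquad \|\rho\|_\infty<n^{-1/4},\qquad \int_0^\tau\|\mathsf d\|^2d\tau'<M. \tag{23}$$
If there is no such time, put $\tau_*=2$. Before $\tau_*$, the assumptions of Step 2 hold, and
$$\sup_t\int|v(\tau,t)|^4d\tau\le C,\qquad \int\|v\|_-^4d\tau\le C. \tag{24}$$
We show that w.h.p. every inequality in (23) still holds at $\tau_*$. For $\zeta$ this is immediate.

**Step 5: the soliton parameters.** For $\mathsf m(k)=1$ and $\mathsf m(k)=k$, consider
$$\langle\mathsf m(D)u,u\rangle-[\mathsf m(\mathcal A-1)v,v].$$
By locality, this equals $N\langle\mathsf m(D)Q_p,Q_p\rangle+O(\sqrt N\|w\|_-)$. Its evolution has the following contributions.

- The deterministic part of (2) conserves the first term.
- The linear terms of (20) conserve the second term.
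- The term $\mathcal N$ changes the second term at a rate $\prec M^4$, because the cubic nonlinearity conserves energy and momentum and $E(\mathcal A-1)-DE$ is local.
- Both Itô corrections equal $\sigma^2\operatorname{Tr}\mathsf m(D)+O(1)$, so they cancel up to $O(1)$.
- The martingale terms are at most $\sqrt n\log n$ w.h.p.
- By (21) and (24), the total contribution of $F_1$ is $\prec\sqrt N$.
- The term $F_2$ contributes at a rate at most $C\sqrt N\|F_2\|_+\|v\|_-$.

Also $\|w(0)\|_-\le\log n$ w.h.p. The invertible derivative in Lemma 1 now gives
$$|a(\tau)|\le C\|v(\tau)\|_-+n^{o(1)}+C(\log\log n)^2\int_0^\tau(1+|a|)(1+\|v\|_-^2)\,d\tau' .$$
By Gronwall's inequality and (24),
$$|a|\le C\|v\|_-+n^{o(1)}<M^2,\qquad \int\mathsf h^4d\tau\prec1 .$$

**Step 6: the correction is small.** We have $|F_2(t)|\le C\|F_2\|_+/\langle t\rangle$. By (21), (24) and Step 5, the function $F_1+F_2$ is $O(M^4/\langle t\rangle)$ uniformly in $\tau$. Its $L^2(d\tau)$ norm at each $t$ is $\prec1/\langle t\rangle$.

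The first bound in (5), and the dual of the second, give
$$\|\rho_1\|_\infty\prec M^4/\sqrt n,\qquad \|\rho_1\|\prec1 .$$

By (22) and Lenglart's inequality, $\sup_\tau\|\rho_2\|\le M^{1/4}$ w.h.p. For fixed $t$ and $s\le2N$, the martingale
$$\tau\mapsto\int_0^\tau\big(U(s-N\tau')\,\Xi\,dW'\big)(t)$$
has quadratic variation $\prec M^4/n$, by (5) and (22). The exponential martingale inequality on a grid of mesh $1/n$ in $(s,t)$ gives $\sup_\tau\|\rho_2\|_\infty\le n^{-1/3}$ w.h.p. Hence $\|\rho\|_\infty<n^{-1/4}$.

Write $\tilde v$ as an element of $\mathcal G$ plus a vector of norm at most $M$. This shows
$$\|\mathcal N(v)-\mathcal N(\tilde v)\|\le C\log n\,\|\rho\|+CM^2\|\rho\|_\infty .$$
Since $N/\ell=O(\log n)$, we get $\|\mathsf d\|\prec\mathsf h+M^{1/4}$. Therefore $\int\|\mathsf d\|^2d\tau<M$.

**Step 7: Girsanov's theorem.** Continue $\tilde v$ after $\tau_*$ by (7). By the definition of $\tau_*$, its path law has relative entropy at most $M/\sigma^2$ with respect to that of $x$. Step 1 and the entropy inequality show that $\tilde v$ violates (18) with probability $O(1/M)$. Together with Steps 5 and 6, this proves that $\tau_*=2$ w.h.p.

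**Step 8: stability.** For $f,g\in\mathcal G$ and $\Lambda\ge1$, split according to whether $|f|^2+|g|^2\le\Lambda$. This gives
$$\|\mathcal N(f)-\mathcal N(g)\|\le C\Lambda\|f-g\|+C\sqrt n\,e^{-\Lambda/C}.$$
Replacing $\tilde v$ or $x$ by a nearest point of $\mathcal G$ changes $\mathcal N$ by $O(M^3)$.

The two processes have the same noise and the same initial value. So $\mathsf r=\|\tilde v-x\|/\sqrt n$ satisfies
$$\frac{d\mathsf r}{d\tau}\le C(\mathsf r+n^{-1/4})\log\Big(2+\frac1{\mathsf r+n^{-1/4}}\Big)+\frac{\|\mathsf d\|}{\sqrt n},\qquad \mathsf r(0)=0 .$$
Osgood's lemma gives $\sup_\tau\mathsf r\to0$. Hence $\sup_\tau\|v-x\|=o(\sqrt n)$ in probability.

At the end of the fiber, $\tau=y/N=1+O(M^2/\sqrt n)$ and $\sqrt N\|Q_p-Q\|\le CM^2$. The process $e^{i\tau\mathcal L}x(\tau)$ has drift $O(\sqrt n)$ and Brownian noise. It therefore changes by $o(\sqrt n)$ between this value of $\tau$ and $1$. The lemma follows with $\phi,y$ evaluated at $z=1$. ∎

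## VII. Conclusion

The spectral efficiency of the bandlimited NLS channel of [5] grows logarithmically with the launch power, for every polynomial dispersion and in the limit of long blocks. The Kerr nonlinearity itself supplies the dispersion that suppresses the interference.

The exact pre-log, which lies between $1/4$ and $1$, is not determined here. It also remains open whether the conclusion holds without cyclic blocks, with a bounded peak-to-average ratio, or with non-ideal filters.

## Appendix: Mathematical Preliminaries

*Bandlimited functions.* We have $|\delta_t(t')|\le C/\langle t-t'\rangle$ and $\|\delta_t\|_-\le C/\langle t\rangle$. Hence, on $\mathbb B$,
$$\|f\|_\infty\le C\|f\|,\qquad |f(t)|\le C\|f\|_+/\langle t\rangle,\qquad \|f\|_-\le\|f\|\le\|f\|_+\le CT\|f\| .$$
A symbol that is smooth on $I$ extends to one with a rapidly decaying kernel. It therefore acts boundedly in $\|\cdot\|_\pm$, and its samples define a function with bounded $\|\cdot\|_+$ norm. Multiplication by a function that is $O(\langle t\rangle^{-2})$, followed by $\Pi$, is local. Since $\langle t\rangle^{-1}\Pi$ has bounded Hilbert–Schmidt norm, local operators have bounded trace norm.

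*Gaussian vectors* [17]. An $L$-Lipschitz function of a standard real Gaussian vector exceeds its mean, or its median, by $r$ with probability at most $e^{-r^2/2L^2}$. A product of two Wick polynomials is the sum, over all contractions between them, of the Wick polynomials with the contracted coefficients.

*Martingales and entropy* [18]. Let a continuous real local martingale start at zero. It exceeds $r$ while its quadratic variation is at most $A$ with probability at most $e^{-r^2/2A}$. For vector-valued martingales, Lenglart's inequality gives the bound $A/r^2$ for the norm.

Adding to (7) an adapted drift with $\int\|\mathsf d\|^2d\tau\le M$ produces a path law $\mathbb P$ with $D(\mathbb P\|\mathbb Q)\le M/\sigma^2$, where $\mathbb Q$ is the original law. For every event $\mathcal E$,
$$\mathbb P(\mathcal E)\le\frac{D(\mathbb P\|\mathbb Q)+\log2}{\log(1/\mathbb Q(\mathcal E))}.$$

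*Van der Corput's lemma.* On an interval, $|\int e^{i\Phi}|\le C/\Lambda$ if $\Phi'$ is monotone and $|\Phi'|\ge\Lambda$. Also $|\int e^{i\Phi}|\le C/\sqrt\Lambda$ if $|\Phi''|\ge\Lambda$.

*Osgood's lemma.* If $0\le r(\tau)\le\delta+C\int_0^\tau r\log(2+1/r)\,d\tau'$ on a bounded interval, then $\sup r\to0$ as $\delta\to0$.
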